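\documentclass[12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}
\title{Robin masses of polyhedral surfaces and the minimal cover time for planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a connected planar graph with $n$ vertices, $|E|$ edges and degrees at most $d$. We prove that, with probability tending to one, the simple random walk needs at least $\big(\frac{1}{2\pi}\tan\frac{\pi}{d}-o(1)\big)|E|\log^2n$ steps to visit every vertex. For $d=3,4,6$ the constant is optimal. This settles a conjecture of Dembo, Peres, Rosen and Zeitouni: the value they predicted is the minimum among graphs whose average degree tends to $d$, while the minimum among all planar graphs of maximal degree $d$ is $d/2$ times smaller. For graphs of genus at most $n^\alpha$, the optimal constant is multiplied by $1-\alpha$. The proofs rest on a comparison of effective resistances with Robin masses of a polyhedral surface. The same comparison turns Morpurgo's inequality for the mean Robin mass into a sharp lower bound for the mean resistance of a planar graph.
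\end{abstract}

\section{Introduction}

Let $\Gamma=(V,E)$ be a finite connected simple graph with $n\ge2$ vertices, each of degree at most $d$ ($d\ge3$). Denote by $\tau$ the number of steps made by the simple random walk on $\Gamma$ until it has visited all the vertices. The \emph{cover time} of $\Gamma$ is $t_{\rm cov}(\Gamma)=\max_{x\in V}\EE_x\tau$, where $x$ is the starting vertex. The \emph{genus} of $\Gamma$ is the least genus of a closed orientable surface in which it embeds.

Jonasson and Schramm \cite{JS} proved by means of circle packings that the number
\begin{equation}
\label{Cd def}
C_d=\liminf_{n\to\infty}\ \min_{\Gamma\ {\rm planar}}\ \frac{t_{\rm cov}(\Gamma)}{n\log^2n}
\end{equation}
is positive. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ} found the asymptotics of the cover time for the two-dimensional lattice torus. Among the problems closing their paper is the conjecture that
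\begin{equation}
\label{conjecture}
C_d=\frac{d}{4\pi}\tan\frac{\pi}{d}\qquad(d=3,4,6),
\end{equation}
these values being supplied by the hexagonal, square and triangular lattices. Later, Matsumoto and Takai \cite{MT} obtained a lower bound of order $n\log^2n/(d(g+1))$ for graphs of genus $g$, under additional assumptions on a circle packing. As far as we know, no lower bound with the optimal constant has been available for any $d$.

The aim of this paper is to find this constant. Put
$$\kappa=\kappa_d=\frac{1}{2\pi}\tan\frac{\pi}{d}.$$
Fix $d\ge3$, $\alpha\in[0,1)$ and $\varepsilon>0$. In Section \ref{sec cover}, we prove that
\begin{equation}
\label{main}
\PP_x\Big(\tau\ge(1-\varepsilon)(1-\alpha)\,\kappa_d\,|E|\log^2n\Big)\to1\qquad(n\to\infty)
\end{equation}
uniformly over all graphs $\Gamma$ of genus at most $n^\alpha$ and all starting vertices $x$. The case $\alpha=0$ contains all planar graphs, and letting $\alpha\to0$ gives the same constant for genus $n^{o(1)}$.

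In Section \ref{sec examples}, we show that for $d=3,4,6$ the constant in (\ref{main}) cannot be increased, either for planar graphs or for any $\alpha\in(0,1)$. For these $d$, this has two consequences. First, the right-hand side of (\ref{conjecture}) is the exact value of the limit (\ref{Cd def}) restricted to graphs with $|E|=(1+o(1))dn/2$. In this sense the three lattices are indeed extremal. Second, (\ref{conjecture}) is false without such a restriction, since pendant paths lower the ratio $|E|/n$ almost for free. The correct values are $C_d=\kappa_d$, that is,
\begin{equation}
\label{Cd}
C_3=\frac{\sqrt3}{2\pi},\qquad C_4=\frac{1}{2\pi},\qquad C_6=\frac{1}{2\sqrt3\,\pi}.
\end{equation}
For the remaining $d$ we obtain $C_d\ge\kappa_d$, and we do not claim that this is an equality.

Our method comes from the spectral theory of Riemann surfaces. Let $X$ be a compact Riemann surface with a smooth conformal metric $\rho^{-2}|dz|^2$, and let $G$ be the Green function of its scalar Laplacian. The \emph{Robin mass} $m(y)$ is the limit of $G(x,y)+\frac1{2\pi}\log\dist(x,y)$ as $x\to y$. In their work on pseudo-laplacians, Kokotov and Korikov \cite{KK} compute Robin masses with the help of the identity
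\begin{equation}
\label{Verlinde}
m(x)+m(y)-2G(x,y)=\frac{1}{2\pi}\log\frac{F(x,y)}{\rho(x)\rho(y)}
\end{equation}
of E. and H. Verlinde \cite{Ver}. Here $F$ depends on the complex structure alone; on the Riemann sphere, $F(x,y)=|x-y|^2$. Thus the left-hand side feels the metric only at the two points $x$ and $y$. By combining (\ref{Verlinde}) with the Ricci flow, they also give a new proof of Morpurgo's theorem \cite{Mor} that the round sphere has the least mean Robin mass for its area.

We carry this idea over to graphs. In Section \ref{sec comparison}, we replace each vertex $v$ by a regular $d$-gon with centre $P_v$ and glue the polygons into a surface $X$. We prove that the effective resistance $R(u,v)$ between distinct vertices of $\Gamma$ satisfies
\begin{equation}
\label{comparison}
R(u,v)\ge\tan\frac{\pi}{d}\,\big[m(P_u)+m(P_v)-2G(P_u,P_v)\big]-C.
\end{equation}
Here and up to the end of Section \ref{sec cover}, $C$ and $c$ stand for positive constants depending only on $d$. The metric of $X$ may be very irregular, but by (\ref{Verlinde}) the right-hand side can be estimated in a metric of constant curvature. This is done in Section \ref{sec uniformization}. There we also deduce from Morpurgo's theorem that
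\begin{equation}
\label{mean resistance}
\sum_{u,v\in V}p_up_vR(u,v)\ge\kappa_d\sum_{v\in V}p_v\log\frac1{p_v}-C
\end{equation}
for any planar $\Gamma$ and any probability vector $p$. In particular, the mean resistance is at least $\kappa_d\log n-C$. For $d=3,4,6$, this is sharp up to the value of $C$.

Several ingredients are borrowed. Comparison of networks with conducting plates goes back to Duffin \cite{Duf}. Surfaces glued from regular polygons were applied to planar maps by Gill and Rohde \cite{GR}. A version of (\ref{comparison}) for circle packings, with an unspecified factor, appears in \cite{JS}, as does the sorting of vertices by their radii. The link between cover times and the Gaussian free field is due to Ding, Lee and Peres \cite{DLP} and Ding \cite{Ding}; we use it in the form proved by Zhai \cite{Zhai}. Estimating the maximum of the free field through a tree is also a standard device (see \cite{BDG}).

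\section{Comparison of resistances with Robin masses}
\label{sec comparison}

For real functions on a surface and on $V$, we write
$$D(f)=\int|\nabla f|^2dS,\qquad \cE(f)=\sum_{uv\in E}(f(u)-f(v))^2.$$
The resistance $R(u,v)$ is the least number such that $(f(u)-f(v))^2\le R(u,v)\cE(f)$ for all $f$. It is a metric on $V$ (see \cite{LP}, Chapter 2). Balls and diameters in $V$ always refer to this metric.

\paragraph{An inequality for regular polygons.} Let $\Pi$ be the regular $d$-gon with centre $0$ and apothem $2$. For a continuous $f\in H^1(\Pi)$, let $a_j$ be the mean of $f$ over the $j$-th side, let $\bar f=\frac1d\sum_ja_j$, and let $f^\circ$ be the mean of $f$ over the unit circle.

\begin{lemma}
\label{polygon lemma}
We have
$$2\tan\frac\pi d\ \sum_{j=1}^d(a_j-\bar f)^2+c\,(\bar f-f^\circ)^2\le D(f).$$
\end{lemma}
\begin{proof}
Write $f=f_0+f_1$, where $f_0$ is the average of $f$ over the $d$ rotations of $\Pi$. Then $D(f)=D(f_0)+D(f_1)$. The numbers $\bar f$ and $f^\circ$ are the same for $f_0$ as for $f$, so the trace and Poincar\'e inequalities give $c(\bar f-f^\circ)^2\le D(f_0)$.

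The side means of $f_1$ are $b_j=a_j-\bar f$, and $\sum b_j=0$. Choose values $\psi_j$ at the corners so that $\sum\psi_j=0$ and their increment along the $j$-th side is $b_j$. Cut $\Pi$ into $d$ triangles with apex $0$, and let $\psi$ be the piecewise linear function with these corner values and with $\psi(0)=0$. The energy of a linear function on a triangle is half the sum, over the sides, of the squared increment times the cotangent of the opposite angle. Our triangles have the angles $\frac{2\pi}d$, $\frac\pi2-\frac\pi d$, $\frac\pi2-\frac\pi d$. Hence
$$D(\psi)=\frac12\cot\frac{2\pi}{d}\sum b_j^2+\tan\frac\pi d\sum\psi_j^2.$$
The least positive eigenvalue of the Laplacian of the $d$-cycle is $4\sin^2\frac\pi d$, so $4\sin^2\frac\pi d\sum\psi_j^2\le\sum b_j^2$. Therefore
$$D(\psi)\le\frac{\cos(2\pi/d)+1}{2\sin(2\pi/d)}\sum b_j^2=\frac12\cot\frac\pi d\sum b_j^2.$$
By the Stokes theorem,
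$$\sum b_j^2=\int_{\partial\Pi}f_1\,d\psi=\int_\Pi df_1\wedge d\psi\le D(f_1)^{1/2}D(\psi)^{1/2}.$$
Thus $2\tan\frac\pi d\sum b_j^2\le D(f_1)$.
\end{proof}

\paragraph{The surface associated with $\Gamma$.} Embed $\Gamma$ in an oriented surface of the least genus. This orders cyclically the edges at each vertex. Take a copy $\Pi_v$ of $\Pi$ for each $v\in V$, and assign the edges at $v$ to consecutive sides of $\Pi_v$ in this order. Glue the two sides assigned to each edge, respecting the orientations. Fold each unassigned side in half and glue its halves together.

The result is a closed oriented polyhedral surface $X$. Topologically, it is the ribbon graph of $\Gamma$ with each boundary circle collapsed to a point, so its genus $g$ equals that of $\Gamma$. The flat structure makes $X$ a Riemann surface. We smooth the metric conformally near the conical points, leaving it unchanged in the inscribed discs of radius $3/2$. Let $G$ and $m$ be the Green function and the Robin mass of the smoothed metric. For $u\ne v$, put
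$$\cM(u,v)=m(P_u)+m(P_v)-2G(P_u,P_v).$$

\begin{lemma}
\label{comparison lemma}
Inequality {\rm(\ref{comparison})} holds, that is, $R(u,v)\ge2\pi\kappa\,\cM(u,v)-C$.
\end{lemma}
\begin{proof}
Let $\nu_v$ be the uniform probability measure on the unit circle of $\Pi_v$, and let
$$f(x)=\int G(x,y)\,d(\nu_u-\nu_v)(y).$$
Denote by $\bar f(w)$ and $f^\circ(w)$ the means of $f$ on $\Pi_w$ defined above. Then $D(f)=f^\circ(u)-f^\circ(v)$.

Let $S$ be the area of $X$. Off the diagonal, $G$ has Euclidean Laplacian $1/S$ in each variable within the flat discs. The mean value formula gives
$$\iint G\,d\nu_u\,d\nu_v=G(P_u,P_v)+\frac1{2S},\qquad\iint G\,d\nu_u\,d\nu_u=m(P_u)+\frac1{2S};$$
in the second formula we used that $\log|x-y|$ has zero mean on the unit circle. Hence $D(f)=\cM(u,v)$.

If $ww'\in E$ and $a$ is the mean of $f$ over the corresponding common side, then
$$(\bar f(w)-\bar f(w'))^2\le2(a-\bar f(w))^2+2(a-\bar f(w'))^2.$$
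The Dirichlet integral is conformally invariant. Summing Lemma \ref{polygon lemma} over the polygons, we therefore obtain
$$\tan\frac\pi d\ \cE(\bar f)+c\,Q\le D(f),\qquad Q:=\sum_{w\in V}(\bar f(w)-f^\circ(w))^2.$$
Consequently,
$$D(f)=f^\circ(u)-f^\circ(v)\le\sqrt{R(u,v)\cE(\bar f)}+\sqrt{2Q}\le\Big(R(u,v)\cot\frac\pi d+\frac2c\Big)^{1/2}D(f)^{1/2}.$$
This gives $\cM(u,v)\le R(u,v)\cot\frac\pi d+2/c$.
\end{proof}

\section{Estimates in the metric of constant curvature}
\label{sec uniformization}

We equip $X$ with a conformal \emph{model metric} and a function $\varrho$ as follows.
\begin{itemize}
\item If $g=0$, the metric is $|dz|^2$, where $z$ is a global coordinate with its pole at a corner of a polygon, and $\varrho=\infty$.
\item If $g=1$, the metric is flat with injectivity radius $1$, and $\varrho=1$.
\item If $g\ge2$, the metric has curvature $-1$, and $\varrho$ is the minimum of $1$ and the injectivity radius.
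\end{itemize}
In this section, distances, discs and areas on $X$ refer to the model metric. The Robin masses are still measured in the metric of the polygons. Let $r_v$ be the model length of a tangent vector at $P_v$ that has unit length in $\Pi_v$. We abbreviate $\varrho_v=\varrho(P_v)$, $\delta_{uv}=\dist(P_u,P_v)$ and $\ell=\log n$.

Lift the embedding of the unit disc of $\Pi_v$ to the universal cover of $X$. By the Koebe theorem, the disc of radius $r_v/4$ about $P_v$ is embedded and lies in $\Pi_v$. For $g\ge2$, the Schwarz lemma also gives $r_v\le2$. Thus $r_v\le4\varrho_v$ in all cases. Let $D_v$ be the disc of radius $r_v/8$ about $P_v$. These discs are pairwise disjoint. For $g\ge1$ the function $\varrho$ is $1$-Lipschitz, so $\varrho_v/2\le\varrho\le3\varrho_v/2$ on $D_v$.

\subsection{Genus zero. Derivation of formula (\ref{mean resistance})}

Let $g=0$. Since $\rho(P_v)=r_v$, identity (\ref{Verlinde}) reads
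\begin{equation}
\label{sphere}
2\pi\cM(u,v)=\log\frac{\delta_{uv}^2}{r_ur_v}.
\end{equation}
Integrating (\ref{Verlinde}) in both variables expresses the mean Robin mass of a metric $f|dz|^2$ of unit area through $f$. In these terms, Morpurgo's theorem is the logarithmic Hardy--Littlewood--Sobolev inequality
$$\int f\log f+\iint f(x)f(y)\log|x-y|^2\ge-1-\log\pi.$$
It holds, in particular, for each bounded, compactly supported probability density $f$ on $\mathbb C$ (see \cite{CL}).

Take $f$ equal to $64p_v/(\pi r_v^2)$ on $D_v$ and to zero elsewhere. The mean of $\log|x-y|^2$ over $D_u\times D_v$ is $\log\delta_{uv}^2$ for $u\ne v$, and it is $\log(r_v^2/64)-\frac12$ for $u=v$. We obtain
$$\sum_{u\ne v}p_up_v\log\frac{64\,\delta_{uv}^2}{r_ur_v}\ge\sum_vp_v\log\frac1{p_v}-1.$$
Together with (\ref{sphere}) and Lemma \ref{comparison lemma}, this proves (\ref{mean resistance}).

\subsection{Arbitrary genus}

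For a domain $U\ni P_u$, let $G_U$ be its Dirichlet Green function with pole at $P_u$, and let $m_U$ be the corresponding Robin mass. If $U\ni P_u$ and $U'\ni P_v$ are disjoint, then
\begin{equation}
\label{Groetzsch}
\cM(u,v)\ge m_U+m_{U'}.
\end{equation}
This is the classical inequality for non-overlapping domains. To verify it, we may assume that the boundaries are smooth and disjoint. Extend $G_U$ and $G_{U'}$ by zero, and put
$$h=G(\cdot,P_u)-G(\cdot,P_v)-G_U+G_{U'}.$$
The function $h$ is Lipschitz on $X$ and harmonic in $U\cup U'$. So its Dirichlet products with $G_U$ and $G_{U'}$ vanish, and $0\le D(h)=h(P_u)-h(P_v)=\cM(u,v)-m_U-m_{U'}$.

\begin{lemma}
\label{distance lemma}
For $u\ne v$, we have
$$R(u,v)\ge\kappa\log\frac{\min\{\delta_{uv}^2,\ \varrho_u\varrho_v\}}{r_ur_v}-C.$$
\end{lemma}
\begin{proof}
For $g=0$, use (\ref{sphere}) and Lemma \ref{comparison lemma}. For $g\ge1$, let $U$ and $U'$ be the discs about $P_u$ and $P_v$ of radii $t_u=\min\{\varrho_u,\delta_{uv}/2\}$ and $t_v=\min\{\varrho_v,\delta_{uv}/2\}$. The number $2\pi m_U$ equals $\log(t_u/r_u)$ in the flat case and $\log(2\tanh(t_u/2)/r_u)$ in the hyperbolic case. So (\ref{Groetzsch}) gives $2\pi\cM(u,v)\ge\log(t_ut_v/r_ur_v)-C$.

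If $\varrho_u,\varrho_v\ge\delta_{uv}/2$, then $t_ut_v=\delta_{uv}^2/4$. If, say, $\varrho_v<\delta_{uv}/2$, then $\varrho_u\le\varrho_v+\delta_{uv}\le3\delta_{uv}/2$, whence $t_ut_v\ge\varrho_u\varrho_v/3$. Now apply Lemma \ref{comparison lemma}.
\end{proof}

\begin{lemma}
\label{area lemma}
If $B\subset V$ has diameter at most $\ell^2$, then $\sum_{v\in B}(r_v/\varrho_v)^2\le Cg\ell^2$.
\end{lemma}
\begin{proof}
For $g=0$ the sum vanishes. Let $g\ge1$, and let $ds_*$ be the model length element divided by $\varrho$. The $ds_*$-diameter of $D_v$ is at most $C$, and its $ds_*$-area is at least $c(r_v/\varrho_v)^2$. Hence it suffices to bound the $ds_*$-area of $Y=\bigcup_{v\in B}D_v$ by $Cg\ell^2$.

For $g\ge2$ we use the collar theorem (\cite{Bus}, Theorems 4.1.1 and 4.1.6). There are at most $3g-3$ simple closed geodesics of length $l\le2\operatorname{arcsinh}1$. They have disjoint collars
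$$\big\{|s|<\operatorname{arcsinh}(1/\sinh(l/2))\big\},\qquad\text{with the metric}\quad ds^2+(l/2\pi)^2\cosh^2s\,d\theta^2.$$
The injectivity radius is at least $\operatorname{arcsinh}1$ outside the collars. Inside a collar, wherever it is at most $\operatorname{arcsinh}1$, its hyperbolic sine equals $\sinh(l/2)\cosh s$. It follows that $\varrho$ is comparable with $l\cosh s$ on each collar. So each collar is conformally a flat cylinder of circumference $2\pi$ on which $ds_*$ is comparable with the flat length element, with absolute constants. The complement of the collars has $ds_*$-area at most $Cg$. For $g=1$, cutting $X$ along a shortest closed geodesic gives one such cylinder, and the complement has zero area.

Put $Z=C_0\ell^2$, where $C_0=C_0(d)$ is large. Suppose first that no $P_u$ with $u\in B$ lies in a cylinder at flat distance greater than $2Z$ from both of its ends. Then $Y$ meets each cylinder only within the distance $3Z$ from the ends, and its $ds_*$-area is at most $CgZ$.

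Suppose now that there is such a point $P_u$. Let $\zeta\in\mathbb C/2\pi i\mathbb Z$ be the flat coordinate centred at $P_u$, and let $U=\{|\Re\zeta|<Z\}$. Since $|\sinh(\zeta/2)|\ge\sinh(Z/2)$ on $\partial U$, the maximum principle gives
$$2\pi G_U\ge\log\frac{\sinh(Z/2)}{|\sinh(\zeta/2)|}.$$
A unit vector of $\Pi_u$ at $P_u$ has $\zeta$-length at most $Cr_u/\varrho_u\le C$. Hence $2\pi m_U\ge Z/2-C$. Also, $m_{D_v}\ge-C$ for each $v$. If some $D_v$ with $v\in B$ were disjoint from $U$, then (\ref{Groetzsch}) and Lemma \ref{comparison lemma} would give $R(u,v)\ge\kappa Z/2-C>\ell^2$, which is impossible. So all these discs meet $U$. Thus $Y\subset\{|\Re\zeta|<2Z\}$, and its $ds_*$-area is at most $CZ$.
\end{proof}

\subsection{Decomposition into clusters}

\begin{lemma}
\label{cluster lemma}
There is $C_1=C_1(d)$ with the following property. Let $B\subset V$ have diameter at most $\ell^2$, and let
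$$1\le q\le\frac{|B|}{C_1(g+1)\ell^2}.$$
Then there is a subset $A\subset B$ with $|A|\ge c|B|/\ell$, and a partition of $A$ into classes of at most $q$ vertices, such that $R(u,v)\ge\kappa\log q-C$ for $u,v$ in different classes.
\end{lemma}
\begin{proof}
It is enough to obtain classes of at most $C'q$ vertices with some $C'=C'(d)$. Indeed, one can then replace $q$ by $q/C'$; for $q<C'$, the partition into single vertices will do.

By Lemma \ref{area lemma}, if $C_1$ is large, at least half of the vertices of $B$ satisfy
\begin{equation}
\label{small cells}
qr_v^2\le\varrho_v^2.
\end{equation}
We discard the others. In view of Lemma \ref{distance lemma}, it remains to arrange that $\delta_{uv}^2\ge cq\,r_ur_v$ for vertices in different classes.

Put $i(v)=\lfloor\log_2r_v\rfloor$ and $h=\lceil\log_2q\rceil+2\le C\ell$. Keep only the vertices for which $i(v)$ belongs to the most frequent residue class modulo $h$. If $i(u)>i(v)$ for two of them, then $r_u\ge2qr_v$. Since $P_v\notin D_u$, we get $\delta_{uv}^2\ge r_u^2/64\ge q\,r_ur_v/32$. Therefore each value of $i$ can be treated separately.

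Fix $i$ and put $t=2^i\sqrt q$. By (\ref{small cells}), $t\le\varrho_v$ for all remaining $v$ with $i(v)=i$. Among the corresponding points $P_v$, choose a maximal family of \emph{centres} at mutual distances at least $t$. Assign each $P_v$ to a centre at distance less than $t$; this defines the classes.

Any disc of radius $4t$ has area at most $Ct^2$, since $t\le1$ in the hyperbolic case. The discs $D_v$ are disjoint and have area at least $c\,4^i$, so each class contains at most $Cq$ vertices. The discs of radius $t/2$ about the centres are disjoint and embedded, so each centre has at most $C$ others within the distance $3t$. Hence the centres can be coloured with a bounded number of colours so that centres of the same colour are at least $3t$ apart. Keep the classes of the colour containing the most vertices. For $u,v$ in different remaining classes, we have $\delta_{uv}^2\ge t^2\ge q\,r_ur_v/4$.
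\end{proof}

\section{Lower bound for the cover time}
\label{sec cover}

In this section, the genus of $\Gamma$ is at most $n^\alpha$. All limits are taken as $n\to\infty$ and are uniform in $\Gamma$ and in the starting vertex.

\subsection{The maximum of the free field}

The Gaussian free field pinned at $v$ is the centred Gaussian vector $(\eta_u)_{u\in V}$ with $\eta_v=0$ and $\EE(\eta_u-\eta_w)^2=R(u,w)$. For $A\subset V$, the number $W(A)=\EE\max_{u\in A}\eta_u$ does not depend on $v$.

We need two standard facts (see \cite{AT}, Chapter 2). The Sudakov--Fernique inequality states that $W(A)\ge\EE\max_A\xi$ for any centred Gaussian vector $\xi$ with $\EE(\xi_u-\xi_w)^2\le R(u,w)$ on $A$. In particular, if the vertices of $A$ are at mutual distances at least $r$, then
\begin{equation}
\label{Sudakov}
W(A)\ge c\sqrt{r\log|A|}.
\end{equation}
The Borell--TIS inequality states that, if $A$ lies in the ball of radius $r$ about $v$, then
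\begin{equation}
\label{Borell}
\PP\big(\max\nolimits_A\eta\le W(A)-s\big)\le e^{-s^2/2r}\qquad(s\ge0).
\end{equation}

\begin{lemma}
\label{field lemma}
If $B\subset V$ has diameter at most $\ell^2$ and $|B|\ge n\exp(-\ell^{0.8})$, then
$$W(B)\ge\big(\sqrt{(1-\alpha)\kappa}-o(1)\big)\ell.$$
\end{lemma}
\begin{proof}
Fix an integer $k\ge1$ and $\theta\in(0,1-\alpha)$, and put $b=\lfloor n^{\theta/(k+1)}\rfloor$. For large $n$, we can apply Lemma \ref{cluster lemma} successively with $q=b,b^2,\dots,b^k$, each time to the subset given by the previous step. We obtain $A\subset B$ with $|A|=n^{1-o(1)}$.

For $1\le j\le k$, join $u,w\in A$ whenever $R(u,w)<\kappa j\log b-C$, with $C$ from Lemma \ref{cluster lemma}. Call the connected components \emph{$j$-clusters}. Each $j$-cluster has at most $b^j$ vertices and, for $j\ge2$, is a union of $(j-1)$-clusters.

We group the clusters into a tree of blocks. Put $\beta=\lfloor|A|^{1/(k+1)}\rfloor$; then $\beta\ge b$ for large $n$. The only block of level $k+1$ is $A$. Suppose that a block of level $j+1$ is a union of $j$-clusters and has at least $\beta^{j+1}$ vertices. Collect its $j$-clusters one by one, closing a block of level $j$ as soon as it has at least $\beta^j$ vertices, and discard the remainder. Each new block has fewer than $2\beta^j$ vertices, so we obtain at least $(\beta-1)/2$ of them. Continue down to level $1$, and choose one vertex in each block of level $1$.

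Attach to the blocks of levels $1,\dots,k$ independent centred Gaussian variables of variance $\sigma^2=(\kappa\log b-C)/2$. For a chosen vertex $u$, let $\xi_u$ be the sum of the $k$ variables attached to the blocks containing $u$. Let $j$ be the highest level at which two chosen vertices $u,w$ lie in different blocks. Then they lie in different $j$-clusters, and
$$\EE(\xi_u-\xi_w)^2=2j\sigma^2\le\kappa j\log b-C\le R(u,w).$$
So $W(B)\ge\EE\max\xi$. Descend the tree, passing each time to the sub-block with the largest variable. Each of the $k$ steps contributes at least $(1-o(1))\sigma\sqrt{2\log\beta}$ to the expectation. Thus
$$W(B)\ge(1-o(1))\,k\sqrt{\kappa\log b\,\log\beta}=\Big(\frac{k}{k+1}\sqrt{\kappa\theta}-o(1)\Big)\ell.$$
Finally, let $k\to\infty$ and $\theta\to1-\alpha$.
\end{proof}

\subsection{Local times}

Let the walk run in continuous time, with exponential holding times of mean one. Let $L_v(s)$ be the time spent at $v$ up to the moment $s$, divided by $\deg v$. Denote by $H_w$ the hitting time of $w$, and put $T_A=\max_{w\in A}H_w$ and $T=T_V$. For the walk started at $v$, the variable $L_v(H_w)$ is exponential with mean $R(v,w)$ (see \cite{LP}, Chapter 2).

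We use the following theorem of Zhai (\cite{Zhai}, Theorem 3.1). Start the walk at $v$ and stop it at the moment $s$ when $L_v$ reaches $t$. Then the vector $\big(\sqrt{2L_u(s)}\,\big)_{u\in V}$ is stochastically dominated by $\big(\max\{\eta_u+\sqrt{2t},0\}\big)_{u\in V}$, where $\eta$ is pinned at $v$. On the event $L_v(T_A)<t$, all the local times $L_u(s)$ with $u\in A$ are positive. Since $\eta$ and $-\eta$ have the same law, it follows that
\begin{equation}
\label{domination}
\PP_v\big(L_v(T_A)<t\big)\le\PP\big(\max\nolimits_A\eta<\sqrt{2t}\,\big).
\end{equation}

For $t>0$, introduce the random set $\cU=\{v\in V:\ L_v(T)<t\}$.

\begin{lemma}
\label{local time lemma}
Let $x$ be any starting vertex.

{\rm a)} For $v\ne w$, we have $\PP_x(v,w\in\cU)\le t/R(v,w)$.

{\rm b)} If $A$ lies in the ball of radius $r$ about $v$ and $W(A)\ge\sqrt{2t+4r}$, then
$$\PP_x(v\in\cU)\le2\exp\Big(-\frac{(W(A)-\sqrt{2t+4r}\,)^2}{2r}\Big).$$
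\end{lemma}
\begin{proof}
a) Apply the strong Markov property at the first visit to $\{v,w\}$. If this visit is at $v$, then $L_v(T)\ge L_v(H_w)$, and the latter variable is exponential with mean $R(v,w)$. It is less than $t$ with probability at most $t/R(v,w)$. The other case is symmetric.

b) The strong Markov property at the first visit to $A$ gives
$$\PP_x(v\in\cU)\le\max_{a\in A}\PP_a\big(L_v(T_A)<t\big).$$
A walk started at $v$ can cover $A$ by first reaching $a$ and then covering $A$ afresh. Since $\EE_vL_v(H_a)\le r$, we have
$$\PP_v\big(L_v(T_A)<t+2r\big)\ge\PP_v\big(L_v(H_a)\le2r\big)\,\PP_a\big(L_v(T_A)<t\big)\ge\tfrac12\PP_a\big(L_v(T_A)<t\big).$$
Now use (\ref{domination}) and (\ref{Borell}).
\end{proof}

\subsection{Derivation of formula (\ref{main})}

We may assume that $\varepsilon<1$. Put
$$t=\tfrac12\big(1-\tfrac\varepsilon2\big)(1-\alpha)\kappa\ell^2,\qquad r=\ell^{2.1}.$$
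We shall show that $\EE_x|\cU|^2=o(n^2)$.

Let $N_v$ be the number of vertices in the ball of radius $r$ about $v$, and let $V_1=\{v:N_v\ge n/\ell\}$. By Lemma \ref{local time lemma}, a),
\begin{equation}
\label{second moment}
\EE_x|\cU|^2\le\frac{n^2t}{r}+\sum_{v\in V}N_v\,\PP_x(v\in\cU)\le o(n^2)+n\sum_{v\in V_1}\PP_x(v\in\cU).
\end{equation}
A subset of $V_1$ with mutual distances greater than $2r$ has at most $\ell$ elements, since the balls of radius $r$ about them are disjoint. Hence $V_1$ is covered by at most $\ell$ balls of radius $2r$. Let $\mathcal B$ be one of them, and let $A$ be a maximal subset of $\mathcal B$ with mutual distances at least $\ell^{1.5}$. There are two cases.

Suppose that $|A|\ge\exp(\ell^{0.7})$. Then $W(A)\ge c\ell^{1.1}$ by (\ref{Sudakov}). For each $v\in\mathcal B$, the set $A$ lies in the ball of radius $4r$ about $v$, and $\sqrt{2t+16r}=O(\ell^{1.05})$. So Lemma \ref{local time lemma}, b) gives $\PP_x(v\in\cU)=o(1)$.

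Suppose that $|A|<\exp(\ell^{0.7})$. Then $\mathcal B$ splits into $|A|$ sets of diameter at most $2\ell^{1.5}$. Those with fewer than $n\exp(-\ell^{0.8})$ elements contain at most $n\exp(\ell^{0.7}-\ell^{0.8})$ vertices in total. Each of the other sets $B$ satisfies the assumptions of Lemma \ref{field lemma}. Therefore $W(B)-\sqrt{2t+8\ell^{1.5}}$ is at least a fixed positive multiple of $\ell$. Applying Lemma \ref{local time lemma}, b) with the radius $2\ell^{1.5}$, we get $\PP_x(v\in\cU)=o(1)$ for all $v\in B$.

Thus $\PP_x(v\in\cU)=o(1)$ uniformly for all but $\ell\,n\exp(\ell^{0.7}-\ell^{0.8})=o(n)$ vertices of $V_1$. By (\ref{second moment}), $|\cU|/n\to0$ in probability. Since $|E|\ge n-1$, with probability tending to one we have
$$T=\sum_{v\in V}\deg v\cdot L_v(T)\ge t\big(2|E|-d|\cU|\big)=(1-o(1))\big(1-\tfrac\varepsilon2\big)(1-\alpha)\kappa|E|\ell^2.$$
The time $T$ is the sum of the first $\tau$ holding times. So (\ref{main}) follows from the law of large numbers.

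\section{Examples. Sharpness of the constants}
\label{sec examples}

In this section, $d=3$, $4$ or $6$, and $\Lambda_d$ is the hexagonal, square or triangular lattice, respectively. We place the origin at the centre of a face for $d=3$, and at a vertex for $d=4,6$.

\paragraph{Green functions of periodic graphs.} Let $\Lambda$ be a connected, locally finite, $\mathbb Z^2$-periodic plane graph. For $k\in\mathbb R^2$, let $\sigma(k)$ be the least energy per period cell among the functions of the form $k\cdot x+\text{periodic}$. This is a positive definite quadratic form. Its determinant does not depend on the choice of the period lattice. Put
$$\kappa(\Lambda)=\frac{1}{2\pi\sqrt{\det\sigma}}.$$
On $\Lambda_d$ the linear functions are harmonic, which gives $\sqrt{\det\sigma}=\cot\frac\pi d$. Thus $\kappa(\Lambda_d)=\kappa_d$.

Let $\mathcal G$ be the Green function of the combinatorial Laplacian on the torus $\Lambda/N\mathbb Z^2$, with zero mean with respect to the degrees. We recall the standard estimate
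\begin{equation}
\label{torus Green}
\mathcal G(x,y)=\kappa(\Lambda)\log\frac{N}{1+\dist(x,y)}+O(1),
\end{equation}
where the remainder depends only on $\Lambda$. It follows from the Fourier transform over the periods. Indeed, for a nonzero quasi-momentum $k\in[-\pi,\pi]^2$, the entries of the inverse of the transformed Laplacian are $\sigma(k)^{-1}+O(|k|^{-1})$. Hence $\mathcal G(x,y)=N^{-2}\sum_{k\ne0}e^{ik\cdot(x-y)}/\sigma(k)+O(1)$, where $k$ runs over the points of $(2\pi/N)\mathbb Z^2$ in a period square and $x,y$ stand for the labels of the cells.

\paragraph{Planar graphs.} Suppose that $\Lambda$ is invariant under $x\mapsto-x$ and coincides with $\Lambda_d$ near the origin. For even $N$, let $\Gamma_N$ be the quotient of $\Lambda/N\mathbb Z^2$ by this involution. It is a simple graph on the sphere, with half as many edges as the torus graph. The random walk on the torus projects to the random walk on $\Gamma_N$. We claim that
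\begin{equation}
\label{upper}
t_{\rm cov}(\Gamma_N)\le(\kappa(\Lambda)+o(1))\,|E|\log^2n\qquad(N\to\infty).
\end{equation}

We use continuous time, which does not change the expectations. Let $H_v$ now be the hitting time of $\{v,-v\}$, and put $U=\mathcal G(\cdot,v)+\mathcal G(\cdot,-v)$. Then $\EE_xH_v=2|E|(U(v)-U(x))$, because both sides vanish at $\pm v$ and have the same Laplacian elsewhere. Define $\gamma_v$ by $N^{\gamma_v}=1+\dist(v,-v)$. By (\ref{torus Green}),
$$h_v:=\max_x\EE_xH_v\le2|E|\,\kappa(\Lambda)\,(2-\gamma_v+o(1))\log N.$$
The Markov property gives Kac's bound $\EE_xH_v^j\le j!\,h_v^j$. Hence, for $\varepsilon\in(0,1/4)$,
$$\PP_x(H_v>s)\le\varepsilon^{-1}e^{-(1-\varepsilon)s/h_v}.$$
Take $s=4(1+4\varepsilon)\kappa(\Lambda)|E|\log^2N$. We have $0\le\gamma_v\le1+o(1)$, and therefore $2/(2-\gamma_v)\ge\max\{1,2\gamma_v\}$. For large $N$, this yields
$$\frac{(1-\varepsilon)s}{h_v}\ge\frac{2(1+2\varepsilon)}{2-\gamma_v}\log N\ge(2\gamma_v+2\varepsilon)\log N.$$
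Consequently, uniformly in $x$,
$$\PP_x(T>s)\le\varepsilon^{-1}N^{-2\varepsilon}\sum_v(1+\dist(v,-v))^{-2}=O(N^{-2\varepsilon}\log N).$$
Restarting the walk at the multiples of $s$, we get $t_{\rm cov}\le(1+o(1))s$. Since $\log n=2\log N+O(1)$, this proves (\ref{upper}).

Take $\Lambda=\Lambda_d$. Then all but at most four vertices of $\Gamma_N$ have degree $d$, and (\ref{upper}) matches (\ref{main}). Together, the two bounds give the value (\ref{conjecture}) for graphs with $|E|=(1+o(1))dn/2$. Moreover, the Green function of $\Gamma_N$ is $\mathcal G(x,y)+\mathcal G(x,-y)$. So (\ref{torus Green}) shows that the mean resistance of $\Gamma_N$ is $\kappa_d\log n+O(1)$, in agreement with (\ref{mean resistance}).

\paragraph{Pendant paths. Derivation of formula (\ref{Cd}).} Enlarge the periods of $\Lambda_d$ by a large factor $K$. Choose an edge far from the centres of symmetry of the new period cell. Delete it, and attach a path of $J$ new vertices to one of its ends. Repeat this at all images of the edge under the new periods and under $x\mapsto-x$. The resulting plane graph $\Lambda$ is connected, periodic and symmetric, and its maximal degree is $d$.

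The pendant paths do not affect $\sigma$. By Thomson's principle, $\sigma(k)$ is the maximum, over periodic divergence-free flows, of twice the pairing of the flow with $k\cdot x$ minus its energy, both taken per cell. Take the optimal flow of $\Lambda_d$ and reroute it around a face at each of the two deleted edges of a cell. This preserves the pairing and changes the energy by a relative amount $O(K^{-2})$. Hence $\kappa(\Lambda)\le\kappa_d+O(K^{-2})$, uniformly in $J$.

On the other hand, the graphs $\Gamma_N$ built from $\Lambda$ satisfy $|E|/n=1+O(K^2/J)$. Apply (\ref{upper}), letting first $N$, then $J$, and then $K$ tend to infinity. We obtain $C_d\le\kappa_d$. The opposite inequality follows from (\ref{main}), since $|E|\ge n-1$.

\paragraph{Graphs of large genus.} Let $\alpha\in(0,1)$ and $k=\lfloor N^{2\alpha/(1-\alpha)}\rfloor$. Choose permutations $s_1,s_2$ of $\{1,\dots,k\}$ such that the graphs with the edges $\{i,s_1(i)\}$, $\{i,s_2(i)\}$ form a family of expanders; random permutations will do (see \cite{HLW}). Take $k$ copies of an $N\times N$ block of period cells of $\Lambda_d$. Join the right side of the $i$-th copy to the left side of the $s_1(i)$-th copy, and its top to the bottom of the $s_2(i)$-th copy.

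The resulting $d$-regular graph $\Gamma$ covers $\Lambda_d/N\mathbb Z^2$. It embeds in a $k$-sheeted cover of the torus branched over one point. So its genus is at most $1+k/2\le n^\alpha$ for large $N$, and $2\log N=(1-\alpha)\log n+O(1)$.

Let $f_i$ be the mean of a function $f$ over the $i$-th copy. By the Poincar\'e inequality, the sum of $(f-f_i)^2$ over this copy is at most $CN^2$ times the energy of $f$ on it. Likewise, for joined copies, $(f_i-f_j)^2$ is at most $C$ times the energy on their union. Together with the expansion property, this shows that the spectral gap of $\Gamma$ is at least $cN^{-2}$.

Let $p_s$ be the heat kernel of the combinatorial Laplacian of $\Gamma$. Since $\Gamma$ covers the torus graph, $p_s(v,v)$ does not exceed the corresponding value on the torus. In particular, $p_{N^2}(v,v)\le CN^{-2}$. The Green function of $\Gamma$ is $\mathcal G_\Gamma=\int_0^\infty(p_s-1/n)\,ds$. Split this integral at $s=N^2$, and use the spectral gap for $s>N^2$. By (\ref{torus Green}), we get
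$$\mathcal G_\Gamma(v,v)\le\kappa_d\log N+C,\qquad\mathcal G_\Gamma(x,v)\ge-C.$$
Therefore
$$\EE_xH_v=2|E|\big(\mathcal G_\Gamma(v,v)-\mathcal G_\Gamma(x,v)\big)\le2|E|(\kappa_d\log N+C).$$
Matthews' inequality \cite{Mat}, $t_{\rm cov}\le(1+\log n)\max_{x,v}\EE_xH_v$, now gives
$$t_{\rm cov}(\Gamma)\le(1+o(1))(1-\alpha)\,\kappa_d\,|E|\log^2n.$$
Thus the factor $1-\alpha$ in (\ref{main}) is optimal as well.

\end{document}
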